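# Asymptotically self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Hou constructed smooth solutions of the 2D Boussinesq and 3D axisymmetric Euler equations with boundary that blow up while staying near an *approximate* self-similar profile. They left open whether an exact smooth profile exists and whether the rescaled solutions converge. We prove that the Boussinesq equations in the half plane have an exact $C^\infty$ self-similar profile, and that this profile is attained asymptotically from $C_c^\infty$ data. The blowup is stable, and the convergence is stable up to finite codimension. The same profile yields asymptotically self-similar blowup of 3D Euler from smooth data in the periodic cylinder, in the ball, and in every smooth, bounded, simply connected domain of revolution with an equatorial plane of symmetry. The proof takes the computer-assisted inequalities of Chen and Hou as input and needs no new computation. We show that these inequalities define a convex invariant set once the history of finitely many coefficients is added to the state. Energy estimates of all orders then provide the compactness for a fixed point argument.

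## 1. Introduction

Smooth solutions of the 3D incompressible Euler equations
$$\partial_t\boldsymbol\omega+v\cdot\nabla\boldsymbol\omega=\boldsymbol\omega\cdot\nabla v,\qquad \boldsymbol\omega=\nabla\times v,\qquad \nabla\cdot v=0 \tag{1.1}$$
can break down in finite time. This paper asks whether such a singularity can have a definite limiting shape. The computations of Luo and Hou [LH] indicate that it can, on the wall of a cylinder. Near the singular ring, the flow is modeled by the Boussinesq equations in $\mathbb H=\{x\in\mathbb R^2:x_2\ge0\}$:
$$\partial_t\omega+u\cdot\nabla\omega=\partial_1\theta,\qquad \partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi), \tag{1.2}$$
where $-\Delta\psi=\omega$ and $\psi|_{x_2=0}=0$.

Chen and Hou [CH, CH2] proved blowup in this scenario. Their solutions are *nearly* self-similar: after rescaling, they remain in a small neighborhood of a numerically constructed profile. This does not exclude persistent oscillation inside that neighborhood. The construction of an exact smooth profile is posed as an open question in [CH, §2.3.2]. We answer it with the following two theorems, whose precise versions are Theorems 3, 4 and 5.

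**Theorem 1.** *There are $\gamma\in(2.918,2.923)$, $T>0$, and nonzero $\Omega,\Theta\in C^\infty(\mathbb H)$, with $\Omega$ and $\nabla\Theta$ decaying at infinity, such that*
$$\omega=s^{-1}\Omega(x/s^\gamma),\qquad \theta=s^{\gamma-2}\Theta(x/s^\gamma),\qquad s=1-t/T,$$
*solves (1.2) exactly. Moreover, there are data $\omega_0,\theta_0\in C_c^\infty(\mathbb H)$ with $u_0\in L^2$ whose solution blows up at time $T$ and satisfies*
$$s\,\omega(s^\gamma x,t)\to\Omega(x),\qquad s^{2-\gamma}\theta(s^\gamma x,t)\to\Theta(x)\qquad\text{in }C^\infty_{loc}(\mathbb H)$$
*at an algebraic rate in $s$. Within the symmetry class, the blowup persists under all small perturbations of these data. The convergence persists after a finite-dimensional correction of the data.*

**Theorem 2.** *Let $D$ be the periodic cylinder, or a smooth, bounded, simply connected domain that is invariant under rotations about the $z$-axis and under $z\mapsto-z$. There is a smooth axisymmetric solution of (1.1) in $D$, tangent to $\partial D$, that blows up in finite time on a circle in $\partial D$. The blowup is asymptotically self-similar with the profile $(\Omega,\Theta)$.*

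### 1.1. A fixed point argument with memory

The stability theorem of [CH] says that orbits starting in a small ball stay in a larger one. Such a statement cannot by itself produce a steady state, since the orbits could approach a limit cycle. We use instead the inequalities behind it.

In [CH] the perturbation is split as $W=W_1+\hat W_2$, where $\hat W_2$ is a convolution in time of finitely many scalar coefficients with fixed kernels. We treat the past values of these coefficients as an independent unknown, as is customary for equations with memory [Da]. In the enlarged state space, the bootstrap assumptions of [CH] define a set that is both invariant and convex.

This set controls only weighted $C^{1/2}$ norms. We prove that such control, together with the outgoing property of the flow, gives dissipative estimates for every Sobolev norm. No smallness is needed in those norms. The Schauder–Tychonoff theorem then gives periodic orbits of arbitrarily small period, and hence a smooth steady state.

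### 1.2. Comparison with the Chen–Hou theorem

For (1.2), Theorem 1 retains stable blowup and adds an exact profile and convergence to it. For (1.1), Theorem 2 adds convergence and treats a class of domains. Its swirl is odd in $z$, as in [LH], whereas the swirl in [CH] is even.

Our results have three limitations.

- They depend on the certified estimates of [CH, CH2], which are stated in §2.3 and are not recomputed here.
- Convergence is proved only up to finite codimension. We do not determine the codimension or prove uniqueness of the profile.
- For 3D Euler we do not prove blowup for an open set of data, which [CH] does in the cylinder.

### 1.3. Review of literature

Exact self-similar profiles for 3D Euler were previously known with $C^{1,\alpha}$ velocity. Elgindi [E] treated small $\alpha$. Chen [C] and Shao–Wei–Zhang–Zhang [SWZZ] reached every $\alpha<1/3$ and proved finite codimension stability. Smooth profiles and asymptotically self-similar blowup are known for the 1D Hou–Luo model [CHH, HQWW, HL].

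Blowup from smooth data without a boundary has recently been obtained by multiscale cascades, following an approach of Córdoba, Martínez-Zoroa and Zheng [CMZ]. See [O, ABC, SWZ], and the introduction of [SWZ] for the corresponding Boussinesq results. These constructions do not produce a self-similar profile. To our knowledge, Theorems 1 and 2 give the first asymptotically self-similar blowup from smooth finite-energy data for (1.2) and (1.1).

Several of our tools come from earlier work. Obtaining steady states from periodic orbits is familiar in kinetic theory [GPV, EMR]. The use of a rapidly decreasing weight to extract damping from an outgoing flow is taken from [CH, §2.7]. The passage from an exact outgoing profile to blowup follows the scheme of [MRRS], which is proposed for this problem in [CH, §2.3.2]; see also [C, HL].

**Organization.** Section 2 states the Boussinesq results and the input from [CH]. Section 3 proves the energy estimates. Section 4 constructs the profile, and Section 5 proves convergence to it. Section 6 treats 3D Euler. Local well-posedness is recorded in Appendix A.

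## 2. Setting and main stability results

We work in the symmetry class
$$\omega\text{ is odd in }x_1,\qquad \theta\text{ is even in }x_1,\qquad \theta(0,x_2)=0. \tag{Sym}$$
Thus $u$, $\theta$ and $\nabla\theta$ vanish at the origin. We write $\zeta=(\omega,\theta)$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $u(\omega)=\nabla^\perp B_0\omega$, where $B_0=(-\Delta)^{-1}$ with the Dirichlet condition.

### 2.1. Dynamic rescaling formulation

Fix $c_l\approx3.006498$ to be the value $\bar c_l$ of [CH]. The rescaled equations are
$$\partial_\tau\omega+V\cdot\nabla\omega=c_\omega\omega+\partial_1\theta,\qquad \partial_\tau\theta+V\cdot\nabla\theta=(c_l+2c_\omega)\theta,\qquad V=c_lx+u. \tag{2.1}$$
Put $s=\exp\int_0^\tau c_\omega$, $\ell=\ell_0e^{-c_l\tau}$ and $t=\int_0^\tau s$. Then (2.1) is equivalent to (1.2) for the functions
$$s^{-1}\omega(x/\ell,\tau),\qquad \ell s^{-2}\theta(x/\ell,\tau). \tag{2.2}$$
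In Section 4 we use the normalization of [CH],
$$c_\omega=\tfrac12c_l+\partial_1u_1(0). \tag{2.3}$$
It conserves $\partial_1\omega(0)$ and $\partial_1^2\theta(0)$ provided $2\partial_1^2\theta(0)=c_l\partial_1\omega(0)$ initially. In Sections 5 and 6, $c_\omega$ is a negative constant. In that case $s=1-t/T$ and $\ell=\ell_0s^\gamma$, with $T=1/|c_\omega|$ and $\gamma=c_l/|c_\omega|$.

**Function spaces.** Define
$$\|f\|_{H^k_p}^2=\sum_{j\le k}\int_{\mathbb H}\langle x\rangle^{2(j+p-1)}|\nabla^jf|^2,\qquad \|\zeta\|_{k,\sigma}^2=\|\omega\|_{H^k_\sigma}^2+\|\theta\|_{H^{k+1}_{2\sigma-1}}^2 .$$
Let $X^k_\sigma$ be the completion in this norm of the $C_c^\infty(\mathbb H)$ pairs satisfying (Sym), and let $X^\infty_\sigma=\bigcap_kX^k_\sigma$. We use only $\sigma\in\{\frac15,\frac14,\frac3{10}\}$.

Tile $\mathbb H$ by squares of side comparable to $\langle x\rangle$ and rescale each to unit size. The usual Sobolev inequalities give
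$$\begin{gathered}\langle x\rangle^{j+p}|\nabla^jf|\lesssim\|f\|_{H^{j+2}_p},\qquad \|fh\|_{H^k_{p+p'}}\lesssim\|f\|_{H^k_p}\|h\|_{H^k_{p'}}\quad(k\ge2),\\ \|f\|_{H^{k+1}_p}^2\lesssim\|f\|_{H^k_p}\|f\|_{H^{k+2}_p},\qquad \|f\|_{H^{k-1}_p}\le\epsilon\|\langle x\rangle^{k+p-1}\nabla^kf\|_{L^2}+C_\epsilon\|f\|_{H^0_p}.\end{gathered} \tag{2.4}$$
The embedding $X^{k+1}_{\sigma'}\subset X^k_\sigma$ is compact when $\sigma'>\sigma$.

### 2.2. Main stability results

Let $(\bar\omega,\bar\theta,\bar c_\omega)$ be the approximate steady state of [CH], and let $E_*=5\cdot10^{-6}$.

**Theorem 3 (Exact profile).** *System (2.1) has a steady state $\zeta_*=(\Omega,\Theta)\in X^\infty_{3/10}$ with a constant $c_\omega=c_\omega^*$. With $V_*=c_lx+u(\Omega)$ and $\gamma=c_l/|c^*_\omega|$, the following hold.*

1. *$|c_\omega^*-\bar c_\omega|\le100E_*$, so that $2.918<\gamma<2.923$. Also $|\Omega-\bar\omega|\le200E_*$ and $|\partial_j\Theta-\partial_j\bar\theta|\le200E_*$ for $j=1,2$.*
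2. *$V_*\cdot x\ge\frac15|x|^2$.*
3. *$\Theta=x_1^2h_*$, where $h_*$ is smooth and strictly positive.*
4. *There are smooth functions $\Omega_\infty,\Theta_\infty$ on the half circle, with $\Theta_\infty(1,0)>0$, such that as $|x|\to\infty$*
$$\Omega=|x|^{-1/\gamma}\Omega_\infty(x/|x|)+O(|x|^{-3/5}),\qquad \Theta=|x|^{1-2/\gamma}\Theta_\infty(x/|x|)+O(|x|^{1/10}).$$

From now on, $\|\cdot\|$ denotes $\|\cdot\|_{60,1/4}$.

**Theorem 4 (Stability and convergence).**

*(a) There is $\epsilon_*>0$ such that, for every $\zeta_0\in X^\infty_{3/10}$ with $\|\zeta_0-\zeta_*\|\le\epsilon_*$, the solution of (1.2) blows up in finite time. After dynamic rescaling, each component of $(\omega,\nabla\theta)$ stays within $200E_*$ of that of $(\bar\omega,\nabla\bar\theta)$.*

*(b) There are $\mu,C>0$ and a finite-dimensional space $\mathcal U$ of $C_c^\infty$ pairs satisfying (Sym) with the following property. Given $M$, let $\epsilon>0$ be sufficiently small, and let $\zeta_0\in X^\infty_{3/10}$ satisfy*
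$$\|\zeta_0\|_{62,3/10}\le M,\qquad \|\zeta_0-\zeta_*\|\le\epsilon. \tag{2.5}$$
*Then there is $\xi\in\mathcal U$ with $\|\xi\|\le C\epsilon$ such that the solution of (2.1) with $c_\omega=c_\omega^*$ and data $\zeta_0+\xi$ is global, and*
$$\|\zeta(\tau)-\zeta_*\|\le C\epsilon e^{-\mu\tau},\qquad \|\zeta(\tau)-\zeta_*\|_{k,1/4}\le C(k,\zeta_0)e^{-\mu\tau/2}\quad\text{for all }k. \tag{2.6}$$

These theorems imply Theorem 1. Let $\chi$ be a radial cutoff equal to $1$ near the origin. The truncation $\zeta_0=\chi(x/R)^2\zeta_*$ satisfies (2.5) for large $R$, with $M$ independent of $R$. The data $\zeta_0+\xi$ are in $C_c^\infty$, and their velocity is $O(|x|^{-3})$ by symmetry. Now apply (2.2) with $\ell_0=1$.

### 2.3. The approximate steady state and the Chen–Hou estimates

Set $W(\zeta)=(\omega-\bar\omega,\ \partial_1(\theta-\bar\theta),\ \partial_2(\theta-\bar\theta))$. Under (2.3), system (2.1) reads
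$$\partial_\tau W=\bar{\mathcal L}W+\mathcal N(W)+\bar{\mathcal F},$$
where $\bar{\mathcal L}$ is linear, $\mathcal N$ is quadratic, and $\bar{\mathcal F}$ is the residual of the approximate profile.

Let $Y$ be the Banach space of $C^3$ triples $f$ that have the parities of $W$ and vanish on $x_1=0$, with norm
$$\|f\|_Y=\sum_{j\le3}\sup_x\Big(\langle x\rangle^{j+1/4}|\nabla^jf_1|+\langle x\rangle^{j+1/2}|\nabla^j(f_2,f_3)|\Big).$$
Let $Y_0$ be the subspace on which $f=O(|x|^3)$, and write $Jf=\nabla^2f(0)$. We use the following results of [CH], whose numerical constants are certified in [CH2].

**(CH1) The profile** [CH, §2.4]. The pair $(\bar\omega,\bar\theta)\in C^{4,1}$ satisfies (Sym), and $2\partial_1^2\bar\theta(0)=c_l\partial_1\bar\omega(0)>0$. For $j\le4$,
$$|\nabla^j\bar\omega|\lesssim\langle x\rangle^{-0.342-j},\qquad |\nabla^j\bar\theta|\lesssim\langle x\rangle^{0.316-j}.$$
In particular $\zeta\mapsto W(\zeta)$ is continuous from $X^5_{1/4}$ to $Y$. Moreover $\bar c_\omega\approx-1.029425$ and
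$$(c_lx+u(\bar\omega))\cdot x\ge0.45|x|^2 .$$
The last bound is a weaker form of the outgoing property (Outgo) in [CH].

**(CH2) The energy** [CH, §§5.3–5.6, Appendix C.1]. The energy $E(W_1,W)$, called $E_4$ there, is a seminorm. It is the maximum of weighted $L^\infty$ norms and $C^{1/2}$ seminorms of $W_1$ and of the moduli of six linear functionals. The explicit weights show that $E=\infty$ if $W_1\in Y\setminus Y_0$, and that for $W_1\in Y_0$
$$E\lesssim\|W_1\|_Y+\|W\|_Y, \tag{2.7}$$
$$|W_{1,1}|\le67E|x|^{-1/16},\qquad |W_{1,2}|+|W_{1,3}|\lesssim E|x|^{-1/3},\qquad \|\langle x\rangle^{-1/6}W_1\|_{C^{1/2}}\lesssim E. \tag{2.8}$$

**(CH3) The decomposition** [CH, §§4.2, 4.4, 5.7]. One writes $W=W_1+\hat W_2$ with
$$\hat W_2(\tau)=\sum_{i=1}^n\int_0^\infty b_i(\tau-\tau')\hat F_i(\tau')\,d\tau',\qquad b_i(\tau)=a_i(W_1(\tau),W(\tau))\quad(\tau\ge0). \tag{2.9}$$
In [CH], $b_i=0$ at negative times.

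The kernels $\hat F_i(\tau)\in Y\cap C^{4,1}$ are $O(|x|^2)$ and supported in $|x|\le1.5\cdot10^{16}$. They are piecewise $C^1$ and exponentially decaying in $\tau$. Each approximates $e^{\tau\bar{\mathcal L}}\bar F_i$ for a fixed triple $\bar F_i$. The error
$$\mathsf R_i=(\partial_\tau-\bar{\mathcal L})(\mathbf 1_{\tau\ge0}\hat F_i)-\delta_{\tau=0}\bar F_i$$
is a finite measure in $\tau$ whose values are $O(|x|^3)$. Thus
$$\partial_\tau W_1=\bar{\mathcal L}W_1+\mathcal N(W)+\bar{\mathcal F}-\sum_ib_i\bar F_i-\sum_ib_i*\mathsf R_i. \tag{2.10}$$
There are two kinds of modes.

- For the *linear modes*, $a_i$ is a bounded linear functional of $W_1\in Y_0$. The first is $a_1=\partial_1u_1(W_{1,1})(0)$. The nonlocal terms of $\bar{\mathcal L}W_1-a_1\bar F_1$ are $O(|x|^3)$ whenever $W_1=O(|x|^2)$. The other linear modes have $J\bar F_i=0$.
- For the *nonlinear modes*, $a_i$ is a continuous function of $W\in Y$ alone. Their sum satisfies $J\sum a_i\bar F_i=J(\mathcal N(W)+\bar{\mathcal F})$ when $W=O(|x|^2)$. The span of their jets $J\bar F_i$ contains the jets of $(x_1x_2,0,0)$ and $(0,x_1x_2,\frac12x_1^2)$.

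**(CH4) The inequalities** [CH, §§5.6–5.9, Appendix D]. There are constants $\beta_i>0$ and $E_\circ\in(0,E_*)$ with the following properties.

First, for each $E'<E_*$ one has $\sup\{|a_i|:E\le E'\}<\beta_i$.

Second, suppose that $E<E_*$ at the present time and that $|b_i|\le\beta_i$ at all earlier times. Let $f$ be any of the weighted values, weighted differences or functionals whose supremum is $E$. Then, along characteristics,
$$\tfrac{d}{d\tau}f=-\alpha f+h,\qquad \alpha>0,\qquad |h|\le\alpha E_\circ. \tag{2.11}$$
This is the form that the verified inequalities take in the proof of [CH, Lemma A.2].

Third, under the same assumptions, componentwise,
$$|W|\le200E_*,\qquad |\hat W_2|\le100E_*,\qquad |c_\omega-\bar c_\omega|\le100E_*. \tag{2.12}$$

Finally, under the same assumptions,
$$\sum_{j=1,2}|u_j(\omega-\bar\omega+\bar\varepsilon)|\,|\partial_j\log\varphi_1|\le8300E_*\qquad\text{for }|x|\le1. \tag{2.13}$$
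Here $\bar\varepsilon$ is a fixed function, the error of the Poisson solver, and
$$\varphi_1=|x_1|^{-1/2}(|x|^{-2.4}+0.6|x|^{-1/2})+0.3|x|^{-1/6}.$$
Indeed, §5.9 of [CH] gives the bound $8300E_*^2$ for the weighted nonlinear terms in the vorticity equation. That bound is a sum of nonnegative terms, listed in Appendix D.1.1 of [CH]. The first is $E_*$ times an upper bound for the left side of (2.13).

## 3. Energy estimates

### 3.1. The elliptic estimates

Let $L=-\nabla\cdot(\mathsf a\nabla)$ be uniformly elliptic with $|\nabla^j\mathsf a|\lesssim_j\langle x\rangle^{-j}$. Let $\psi\in H^{k+2}_{\sigma-2}$ vanish on $x_2=0$. Apply the local interior and boundary estimates on the squares of §2.1, and absorb the intermediate derivatives by (2.4). This gives
$$\|\psi\|_{H^{k+2}_{\sigma-2}}\le C_k\Big(\|\langle x\rangle^{k+\sigma-1}\nabla^kL\psi\|_{L^2}+\|\psi\|_{H^0_{\sigma-2}}\Big). \tag{3.1}$$

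**Lemma 3.1.** *If $\omega$ is odd in $x_1$, then $\|B_0\omega\|_{H^{k+2}_{\sigma-2}}\lesssim_k\|\omega\|_{H^k_\sigma}$.*

*Proof.* By density we may take $\omega\in C_c^\infty$. Then $\psi=B_0\omega$ vanishes on both sides of the first quadrant $Q$, and $\nabla^j\psi=O(|x|^{-2-j})$ at infinity. Put $m=\langle x\rangle^{\sigma-2}$. The Poincaré inequality in the angle and an integration by parts give
$$4\int_Q\frac{m^2\psi^2}{|x|^2}\le\int_Q|\nabla(m\psi)|^2=\int_Qm^2\psi\omega+\int_Q|\nabla m|^2\psi^2 .$$
Since $|\nabla m|\le(2-\sigma)m/\langle x\rangle$, we obtain $(4-(2-\sigma)^2)\|\psi\|_{H^0_{\sigma-2}}\le\|\omega\|_{H^0_\sigma}$. Now use (3.1). ∎

### 3.2. Dissipative estimates of all orders

To cover 3D Euler as well, we consider
$$\partial_\tau\omega+V\cdot\nabla\omega=c_\omega\omega+g\cdot\nabla\theta,\qquad \partial_\tau\theta+V\cdot\nabla\theta=(c_l+2c_\omega)\theta, \tag{3.2}$$
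where $V=c_lx+u$ and $u=\nabla^\perp\psi$, with $\psi$ odd in $x_1$ and zero on $x_2=0$. Fix $\sigma\in\{\frac14,\frac3{10}\}$.

**Definition 3.2.** A family of tuples $(\zeta,\psi,g,c_\omega)$ with $\zeta\in X^\infty_\sigma$ is *controlled* if the following hold uniformly over the family.

- **(C1)** $-1.03\le c_\omega\le-1.02$ and $V\cdot x\ge\frac1{10}|x|^2$.
- **(C2)** $|\omega|+|\nabla u|\lesssim\langle x\rangle^{-1/32}$ and $|\nabla\theta|\lesssim\langle x\rangle^{-1/3}$. The functions $\omega,\nabla u,\nabla\theta$ are equicontinuous on bounded sets.
- **(C3)** $|g|\le2$ and $|\nabla^jg|\lesssim_j\langle x\rangle^{-j}$. For some $L$ as in §3.1 and all $k$,
$$\|\psi\|_{H^{k+2}_{\sigma-2}}\lesssim_k\|\omega\|_{H^k_\sigma},\qquad \|L\psi-\omega\|_{H^k_\sigma}\lesssim_k\|\omega\|_{H^0_\sigma}.$$

For the Boussinesq system, $g=(1,0)$ and (C3) follows from Lemma 3.1.

Let $\phi>0$ be a smooth, radial, nonincreasing function that is constant near $0$ and near infinity. Put $\rho=\phi\langle x\rangle^{k+\sigma-1}$ and
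$$\mathcal E_0=\int\omega^2\langle x\rangle^{2\sigma-2}+\theta^2\langle x\rangle^{4\sigma-4},\qquad \mathcal E_k=\int\big(|\nabla^k\omega|^2+\langle x\rangle^{2\sigma}|\nabla^{k+1}\theta|^2\big)\rho^2 .$$
By (2.4), $\mathcal E_0+\mathcal E_k$ is equivalent to $\|\zeta\|_{k,\sigma}^2$.

**Proposition 3.3.** *Fix a controlled family and $k\ge60$. There are a weight $\phi$ and constants $C,C_k$ such that every solution of (3.2) with values in the family satisfies*
$$\mathcal E_0'\le-\tfrac1{10}\mathcal E_0+C,\qquad \mathcal E_k'\le-\tfrac1{10}\mathcal E_k+C_k\mathcal E_0. \tag{3.3}$$
*In particular, $\|\zeta(\tau)\|_{k,\sigma}\lesssim_k1+\|\zeta(0)\|_{k,\sigma}$.*

*Proof.* Let $\lambda(x)$ be the smallest eigenvalue of the symmetric part of $\nabla V$, and set
$$q=\frac{V\cdot x}{\langle x\rangle^2},\qquad d_0=c_\omega+c_l+(\sigma-1)q .$$
By (C2), $q$ and $\lambda$ tend to $c_l$ at infinity, uniformly over the family. Hence $d_0\to c_\omega+\sigma c_l\le-0.118$. By (C1), $\lambda(0)\ge\frac1{10}$. Since $V$ is tangent to the wall and $|V|\lesssim\langle x\rangle$, the integrations by parts below produce no boundary terms.

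**Step 1: The lowest order.** Using $\nabla\cdot V=2c_l$, we have
$$\tfrac12\mathcal E_0'=\int d_0\big(\omega^2\langle x\rangle^{2\sigma-2}+2\theta^2\langle x\rangle^{4\sigma-4}\big)+\int\omega\,g\cdot\nabla\theta\,\langle x\rangle^{2\sigma-2}. \tag{3.4}$$
Outside a fixed ball, $d_0\le-0.11$. Inside it, $d_0$, $\omega$ and $\theta$ are bounded. Since $\sigma<\frac13$, (C2) bounds $\|\nabla\theta\|_{H^0_\sigma}$. Thus $\mathcal E_0'\le-0.22\mathcal E_0+C\mathcal E_0^{1/2}+C$, which gives the first inequality in (3.3).

**Step 2: The top order.** Put $F=\nabla^k\omega$ and $G=\langle x\rangle^\sigma\nabla^{k+1}\theta$, viewed as full tensors. In $\nabla^m(V\cdot\nabla f)$ there are $m$ terms in which exactly one derivative falls on $V$. Their inner product with $\nabla^mf$ is at least $m\lambda|\nabla^mf|^2$. Set
$$d_1=d_0+k(q-\lambda),\qquad d_2=2d_0+(k+1)(q-\lambda),\qquad \nu=\langle x\rangle^\sigma|\nabla\theta| .$$
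Differentiating (3.2), we find
$$\begin{aligned}\tfrac12\mathcal E_k'\le{}&\int\big(\max(d_1,d_2)+\langle x\rangle^{-\sigma}+V\cdot\nabla\log\phi\big)(|F|^2+|G|^2)\rho^2\\&+\int\nu|\nabla^{k+1}u||G|\rho^2+C_\phi\,\mathcal E_k^{1/2}\big(I+\|\zeta\|_{k-1,\sigma}\big).\end{aligned} \tag{3.5}$$
The term $\langle x\rangle^{-\sigma}$ accounts for $g\cdot\nabla\nabla^k\theta$, and $\|\zeta\|_{k-1,\sigma}$ accounts for the derivatives of $g$. The remaining commutators are bounded by
$$I=\sum_{\substack{i+j=k\\ i,j\ge1}}\Big\|\langle x\rangle^{k+\sigma-1}|\nabla^i\nabla u|\big(|\nabla^j\omega|+\langle x\rangle^\sigma|\nabla^j\nabla\theta|\big)\Big\|_{L^2}.$$

**Step 3: The nonlocal term and the choice of $\phi$.** Apply (3.1) to $\phi\psi$. The commutators with $\phi$ contain at most $k+1$ derivatives of $\psi$. Hence (C3) gives
$$\|\rho\nabla^{k+1}u\|_{L^2}\le\Lambda\|\rho F\|_{L^2}+C_\phi\|\zeta\|_{k-1,\sigma},$$
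where $\Lambda$ *does not depend on $\phi$*. The second integral in (3.5) is therefore at most
$$\tfrac1{100}\mathcal E_k+50\Lambda^2\int\nu^2|G|^2\rho^2+C_\phi\|\zeta\|_{k-1,\sigma}^2 .$$

Consider the function
$$d=\max(d_1,d_2)+\langle x\rangle^{-\sigma}+50\Lambda^2\nu^2,$$
which is independent of $\phi$. At the origin, $q=\nu=0$, $d_0\le2$ and $\lambda\ge\frac1{10}$. Since $k\ge60$, we get $d(0)\le-1$. At infinity $\nu\to0$, so $\limsup d\le-0.118$.

By (C2), $d$ is uniformly bounded, and $d\le-\frac1{10}$ outside a fixed annulus $0<r_0\le|x|\le r_1$. By (C1),
$$V\cdot\nabla\log\phi\le\tfrac1{10}|x|\phi'/\phi\le0.$$
We choose $\phi$ to decrease so fast on this annulus that $d+V\cdot\nabla\log\phi\le-\frac1{10}$ everywhere. Then
$$\tfrac12\mathcal E_k'\le-0.09\,\mathcal E_k+C\mathcal E_k^{1/2}\big(I+\|\zeta\|_{k-1,\sigma}\big)+C\|\zeta\|_{k-1,\sigma}^2. \tag{3.6}$$

**Step 4: The intermediate derivatives.** On a square $Q$ of side $l$, put $N_Q(f)=\sum_{m=1}^kl^{m-k}\|\nabla^mf\|_{L^2(Q)}$. Subtract the means of $f$ and $h$ and apply the Gagliardo–Nirenberg–Moser inequality. For $i,j\ge1$ with $i+j=k$, this gives
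$$\|\nabla^if\,\nabla^jh\|_{L^2(Q)}\le C_k\big(N_Q(h)\operatorname{osc}_Qf+N_Q(f)\operatorname{osc}_Qh\big). \tag{3.7}$$
Let $\epsilon>0$. By the decay in (C2), all but finitely many squares of our tiling satisfy
$$\operatorname{osc}_Q\nabla u+\operatorname{osc}_Q\omega+\big(\sup\nolimits_Q\langle x\rangle^\sigma\big)\operatorname{osc}_Q\nabla\theta\le\epsilon .$$
By equicontinuity, a fixed subdivision of the remaining squares achieves the same bound. Apply (3.7) with $f=\nabla u$ and $h=\omega$ or $\nabla\theta$, multiply by the weights, and sum the squares. Using (C3), we obtain
$$I\le C_k\epsilon\|\zeta\|_{k,\sigma}+C_\epsilon\|\zeta\|_{k-1,\sigma}.$$
Insert this in (3.6) and choose $\epsilon$ small. Finally, bound $\|\zeta\|_{k-1,\sigma}$ by the last inequality in (2.4). This proves (3.3). ∎

## 4. Construction of an exact steady state

In this section $c_\omega$ is given by (2.3), and $\sigma=\frac3{10}$.

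### 4.1. Prescribing the past

Let $\mathcal B$ be the set of $b\in L^\infty((-\infty,0);\mathbb R^n)$ with $|b_i|\le\beta_i$. With the weak-$*$ topology it is convex, compact and metrizable. Define
$$\mathcal Wb=\sum_i\int_0^\infty b_i(-\tau')\hat F_i(\tau')\,d\tau',\qquad E[\zeta,b]=E\big(W(\zeta)-\mathcal Wb,\ W(\zeta)\big).$$
The functions $\mathcal Wb$, $b\in\mathcal B$, are bounded in $C^{4,1}$ and supported in a fixed ball. By the Arzelà–Ascoli theorem, $\mathcal W:\mathcal B\to Y$ is continuous.

We call $(\zeta,b)\in X^\infty_{3/10}\times\mathcal B$ *admissible* if $E[\zeta,b]<E_*$. In that case $W(\zeta)=O(|x|^2)$, and (2.3) preserves this property.

Given an admissible pair, let $\zeta(\tau)$ be the local solution of (2.1), (2.3) from Lemma A.1. It does not depend on $b$. We continue $b$ to positive times by (2.9). For this purpose, extend the linear functionals $a_i$ boundedly from $Y_0$ to $Y$, keeping the formula for $a_1$. The nonlinear modes are then known functions of $\tau$. The linear modes solve a linear Volterra equation of the second kind with bounded kernel and continuous forcing. So the continuation exists and is unique. Write $b^\tau=b(\tau+\cdot)|_{(-\infty,0)}$.

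**Lemma 4.1.** *For an admissible pair, and as long as $\zeta(\tau)$ exists, we have $b^\tau\in\mathcal B$ and*
$$E[\zeta(\tau),b^\tau]\le\max\big(E[\zeta,b],\,E_\circ\big). \tag{4.1}$$
*The bounds (2.12) and (2.13) hold for every admissible pair.*

*Proof.* **Cubic vanishing.** Differentiating (2.9) shows that $W_1=W-\mathcal Wb^\tau$ solves (2.10) for almost every $\tau$, whatever the past of $b$. Also $W_1=O(|x|^2)$. Apply $J$ to (2.10). By (CH3), everything cancels except the local terms of $\bar{\mathcal L}W_1$. The transport field vanishes at the origin, so $JW_1$ solves a homogeneous linear ODE. Since $JW_1=0$ initially, $W_1(\tau)\in Y_0$ for all $\tau$. By (2.7), the energy is finite and continuous in $\tau$.

**Dependence on the past.** We check that (CH4) applies to a nonzero past. The past enters the estimates of [CH, §5] in only two ways.

First, it enters through $\hat W_2$, its numerical stream function, the associated Poisson error, and the residuals $b_i*\mathsf R_i$. Each of these is a convolution of the $b_i$ with fixed kernels. In [CH, §5.7] they and their derivatives are bounded by $\beta_i$ times the integral over $(0,\infty)$ of the modulus of the kernel, summed over $i$. These bounds hold for every $b^\tau\in\mathcal B$.

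Second, it enters the ODE for the functional $\partial_1u_1(\omega-\bar\omega)(0)$ in [CH, §5.6.2]. That ODE is obtained by differentiating (2.9), where the relevant scalar kernels are supported in intervals $[0,T_i]$. For an arbitrary past, the resulting identity is the one written there for times larger than all the $T_i$. It uses the relation $b_1=a_1(W_1)$ only at the present time. In the verified inequality [CH, Appendix D.1.3], every delayed value of $b_i$ is bounded by $\beta_i$.

All other terms involve only $W$ and $W_1$ at the present time. They are estimated using $E$, the symmetries, and the cubic vanishing. Hence (2.11)–(2.13) hold whenever $E<E_*$ and $b^\tau\in\mathcal B$.

**Bootstrap.** While $E<E_*$, the first assertion of (CH4) gives $b^\tau\in\mathcal B$. Integrating (2.11) gives $|f(\tau)|\le\max(|f(0)|,E_\circ)$, and the supremum over $f$ is (4.1). The right side of (4.1) is less than $E_*$, so continuity closes the argument. ∎

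**Lemma 4.2.** *The states $\zeta$ of admissible pairs form a controlled family, and they satisfy $V\cdot x\ge\frac15|x|^2$. Consequently the solution in Lemma 4.1 is global.*

*Proof.* The bound on $c_\omega$ in (C1) follows from (2.12). By (2.8), (CH1) and (CH3),
$$|\omega|\lesssim\langle x\rangle^{-1/16},\qquad |\nabla\theta|\lesssim\langle x\rangle^{-1/3},\qquad \|\langle x\rangle^{-1/6}(\omega,\nabla\theta)\|_{C^{1/2}}\lesssim1 .$$
Split the singular integral for $\nabla u$ at distance $\langle x\rangle^{-1}$ from $x$, using the Hölder bound on the inner part, as in [CH, §6.3.3]. This gives $|\nabla u|\lesssim\langle x\rangle^{-1/16}\log(2+|x|)$. Local Schauder estimates give equicontinuity of $\nabla u$. Thus (C2) holds.

It remains to prove the outgoing bound. Put $f=\omega-\bar\omega$. By (CH1), it suffices to show that $|u(f)\cdot x|\le0.21|x|^2$.

**The region $|x|\le1$.** Each term of $\varphi_1$ decreases in $|x_1|$ and $|x_2|$, and $\varphi_1\le1.9|x_1|^{-1/2}|x|^{-2.4}$. Hence $|\partial_j\log\varphi_1|\ge|x_j|/|x|^2$. The bound (2.13) covers both $f$ and the zero perturbation. Subtracting the two cases gives
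$$|u(f)\cdot x|\le2\cdot8300E_*|x|^2=0.083|x|^2 .$$

**The region $|x|\ge1$.** By (2.8), (2.12) and the support of $\hat W_2$,
$$|f(y)|\le\big(67+100\,(1.5\cdot10^{16})^{1/16}\big)E_*|y|^{-1/16}\le1100E_*|y|^{-1/16}.$$
Extend $f$ oddly to $\mathbb R^2$. We have $u(f)(0)=0$, and the Biot–Savart kernel $K$ satisfies
$$|K(x-y)-K(-y)|=\frac{|x|}{2\pi|y||x-y|}.$$
For a unit vector $e$, the integral of $|y|^{-17/16}|e-y|^{-1}$ is at most $3\pi$ over $|y|\le\frac12$, at most $9\pi$ over $\frac12\le|y|\le2$, and at most $64\pi$ over $|y|\ge2$. Therefore
$$|u(f)(x)|\le38\cdot1100E_*|x|^{15/16}\le0.21|x| .$$

Global existence now follows from Lemma 4.1, Proposition 3.3 and Lemma A.1. ∎

### 4.2. Proof of Theorem 3

**The invariant set.** Cut off and mollify $(\bar\omega,\bar\theta)$. Then restore (Sym) and the Taylor coefficients at the origin by small smooth corrections. By (CH1), this gives a $C_c^\infty$ pair $\zeta^0$ with $W(\zeta^0)\in Y_0$ as small as we wish. By (2.7), we may assume $E[\zeta^0,0]\le E_\circ$.

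Let $\beta_i'=\sup\{|a_i|:E\le E_\circ\}<\beta_i$, and let $\mathcal B'\subset\mathcal B$ be defined by $|b_i|\le\beta_i'$. Take the energies and constants of Proposition 3.3 for the family in Lemma 4.2. Choose $R_0\ge10C$ and $R_k\ge10C_kR_0$ so large that $(\zeta^0,0)$ belongs to
$$\mathcal K=\big\{(\zeta,b)\in X^\infty_{3/10}\times\mathcal B':\ E[\zeta,b]\le E_\circ,\ \ \mathcal E_0(\zeta)\le R_0,\ \ \mathcal E_k(\zeta)\le R_k\text{ for all }k\ge60\big\}.$$
This set is convex, because $E[\zeta,b]$ is a seminorm of an affine function of $(\zeta,b)$.

Give $\mathcal K$ the topology of $X^\infty_{1/4}\times\mathcal B$. It is precompact by the compact embeddings of §2.1. It is closed by Fatou's lemma, (2.7), and the continuity of $\mathcal W$. So $\mathcal K$ is compact and metrizable.

By Lemmas 4.1 and 4.2 and by (3.3), the map $\Phi_\tau(\zeta,b)=(\zeta(\tau),b^\tau)$ sends $\mathcal K$ into itself. Its first component is continuous by Lemma A.1. Along a convergent sequence in $\mathcal K$, the nonlinear modes and the forcing in the Volterra equation converge pointwise and boundedly on $[0,\tau]$. Hence so do the solutions of that equation. Thus $\Phi_\tau$ is continuous.

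**The fixed point.** By the Schauder–Tychonoff theorem, $\Phi_{2^{-m}}$ has a fixed point $(\zeta_m,b_m)\in\mathcal K$ for each $m$. Pass to a subsequence converging to some $(\zeta_*,b_*)\in\mathcal K$.

The system (2.1), (2.3) is autonomous, so the solution from $\zeta_m$ has period $2^{-j}$ for every $j\le m$. By continuous dependence, the solution from $\zeta_*$ has period $2^{-j}$ for every $j$. It is continuous in time, hence constant. Thus $\zeta_*$ is a steady state. Items 1 and 2 follow from (2.12) and Lemma 4.2.

**Positivity.** By (Sym), $h_*=\Theta/x_1^2$ and $V_{*,1}/x_1$ are smooth, and
$$V_*\cdot\nabla h_*=\big(c_l+2c_\omega^*-2V_{*,1}/x_1\big)h_* .$$
So the sign of $h_*$ is constant along trajectories of $V_*$. By item 2, every backward trajectory tends to the origin, where $h_*=\frac12\partial_1^2\bar\theta(0)>0$. This proves item 3.

**Far-field asymptotics.** Put $r=|x|$. By (2.4) and Lemma 3.1,
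$$\Omega=O(r^{-3/10}),\qquad \Theta=O(r^{2/5}),\qquad u(\Omega)=O(r^{7/10}),$$
and each derivative gains a factor $r^{-1}$. The steady equations give
$$r\partial_r(r^{1/\gamma}\Omega)=O(r^{1/\gamma-3/5}),\qquad r\partial_r(r^{2/\gamma-1}\Theta)=O(r^{2/\gamma-9/10}),$$
and the same bounds hold for all angular derivatives. Both exponents are negative, so integration in $r$ gives the expansions in item 4.

On the wall, $\partial_1\log\Theta=(c_l+2c_\omega^*)/V_{*,1}=(1-2/\gamma)x_1^{-1}+O(x_1^{-13/10})$ as $x_1\to+\infty$. Hence $\Theta_\infty(1,0)>0$. ∎

### 4.3. Proof of Theorem 4(a)

The change of data $(\omega,\theta)\mapsto(\kappa_1\omega(\kappa_2x),\ \kappa_1^2\kappa_2^{-1}\theta(\kappa_2x))$ comes from a symmetry of (1.2). It multiplies $\partial_1\omega(0)$ by $\kappa_1\kappa_2$ and $\partial_1^2\theta(0)$ by $\kappa_1^2\kappa_2$. Taking $\kappa_1,\kappa_2$ near $1$, we may assume that these two numbers agree for $\zeta_0$ and $\zeta_*$.

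Then $f=W(\zeta_0)-W(\zeta_*)$ is small in $Y$ and is $O(|x|^2)$. By (Sym) and (CH3), $Jf$ lies in the span of the jets $J\bar F_i$.

The range of $J\mathcal W$ on $L^\infty$ is a finite-dimensional space, hence closed. Testing with approximate delta functions shows that it contains each $J\hat F_i(0^+)=J\bar F_i$. So there is $b'$ with $J\mathcal Wb'=Jf$ and $\|b'\|_{L^\infty}\lesssim\|f\|_Y$.

Since $\beta_i'<\beta_i$ and $E_\circ<E_*$, estimate (2.7) shows that $(\zeta_0,b_*+b')$ is admissible when $\epsilon_*$ is small. By Lemmas 4.1 and 4.2, the rescaled solution is global and satisfies (2.12). As $c_\omega\le-1.02$, the physical time $t$ tends to a finite limit. The physical value of $\partial_1u_1(0)$ is $s^{-1}(c_\omega-c_l/2)$, which tends to $-\infty$. ∎

## 5. Finite codimension stability

From now on $c_\omega=c_\omega^*$. The perturbation $w=(w_\omega,w_\theta)=\zeta-\zeta_*$ solves
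$$\partial_\tau w=\mathcal Lw+\mathcal G,\qquad \mathcal G=-u(w_\omega)\cdot\nabla w, \tag{5.1}$$
where
$$\mathcal Lw=-V_*\cdot\nabla w-u(w_\omega)\cdot\nabla\zeta_*+\big(c_\omega w_\omega+\partial_1w_\theta,\ (c_l+2c_\omega)w_\theta\big).$$
By Lemma 3.1, $\mathcal L$ is a bounded perturbation of the transport operator $-V_*\cdot\nabla$ on every $X^k_{1/4}$ with $k\ge4$. So it generates a strongly continuous semigroup $S(\tau)$ on $X=X^{60}_{1/4}$ that preserves $X^\infty_{1/4}$.

### 5.1. Linear stability

**Proposition 5.1.** *There are $\mu\in(0,\frac1{40})$, $\eta>0$, a finite-rank projection $P$ on $X$ commuting with $S(\tau)$, and a Euclidean norm $|\cdot|$ on $PX$, such that*
$$\|S(\tau)(1-P)\|\lesssim e^{-(\mu+\eta)\tau},\qquad \langle\mathcal Lp,p\rangle\ge(\eta-\mu)|p|^2\quad\text{for }p\in PX .$$

*Proof.* Apply the computation of Proposition 3.3 to a smooth solution of $\partial_\tau w=\mathcal Lw$, with $k=60$, $\sigma=\frac14$, $V=V_*$ and $\nu=\langle x\rangle^{1/4}|\nabla\Theta|$. Since $\zeta_*\in X^\infty_{3/10}$, the terms that replace $I$ are all bounded by $C\|w\|_{59,1/4}$. So is the contribution of $u(w_\omega)\cdot\nabla\Omega$. Steps 2 and 3 and (2.4) therefore give
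$$\mathcal E_{60}'\le-\tfrac1{10}\mathcal E_{60}+C\mathcal E_0 .$$
At the lowest order, Lemma 3.1 and the decay of $\zeta_*$ give
$$\|\partial_1w_\theta\|_{H^0_{1/4}}+\|u(w_\omega)\cdot\nabla\Omega\|_{H^0_{1/4}}+\|u(w_\omega)\cdot\nabla\Theta\|_{H^0_{-1/2}}\lesssim\|w\|_{0,1/5}.$$
As in (3.4), it follows that $\mathcal E_0'\le-\frac1{10}\mathcal E_0+C\|w\|_{0,1/5}^2$. For large $A$, the equivalent Hilbert norm $\|w\|_A^2=\mathcal E_{60}+A\mathcal E_0$ thus satisfies
$$\|S(1)w\|_A^2\le e^{-1/20}\|w\|_A^2+C\int_0^1\|S(\tau)w\|_{0,1/5}^2\,d\tau. \tag{5.2}$$
By density, (5.2) holds on $X$.

If $w_m\rightharpoonup0$ in $X$, the integral in (5.2) tends to zero, by compactness of $X\subset X^0_{1/5}$ and dominated convergence. Let $\Pi_m$ be the orthogonal projection onto the first $m$ vectors of an orthonormal basis. It follows that
$$\limsup_m\|S(1)(1-\Pi_m)\|_A\le e^{-1/40}.$$
So the essential spectral radius of $S(1)$ is at most $e^{-1/40}$. Outside that disc, the spectrum consists of isolated eigenvalues of finite multiplicity.

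Choose $\mu\in(0,\frac1{40})$ so that no eigenvalue has modulus $e^{-\mu}$. Let $P$ be the Riesz projection for the eigenvalues of larger modulus. It is real and commutes with $S(\tau)$. The first estimate follows from the spectral radius formula. On $PX$ the generator is a matrix whose eigenvalues have real part larger than $-\mu$. The second estimate then holds for a suitable inner product and small $\eta$. ∎

Since $C_c^\infty$ pairs are dense in $X$, we can choose a space $\mathcal U$ of such pairs for which $P:\mathcal U\to PX$ is an isomorphism.

### 5.2. Proof of Theorem 4(b)

For $p\in PX$ with $|p|\le\epsilon$, let $\xi(p)\in\mathcal U$ be determined by $P(\zeta_0+\xi(p)-\zeta_*)=p$. It is affine in $p$, and $\|\xi(p)\|\lesssim\epsilon$. Solve (2.1) with data $\zeta_0+\xi(p)$. Let $\tau_*(p)$ be the supremum of the times up to which the solution exists and satisfies $|Pw(\tau)|\le\epsilon e^{-\mu\tau}$.

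**Bootstrap.** We claim that
$$\|w(\tau)\|\le C_1\epsilon e^{-\mu\tau}\qquad\text{for }\tau<\tau_*(p), \tag{5.3}$$
where $C_1$ is independent of $M$ and $\epsilon$. Assume this bound with $2C_1$ in place of $C_1$.

By Theorem 3, (2.4) and Lemma 3.1, the elements of $X^\infty_{3/10}$ in a small $\|\cdot\|$-ball around $\zeta_*$ form a controlled family with $\sigma=\frac3{10}$. For small $\epsilon$, Proposition 3.3 gives $\|\zeta(\tau)\|_{62,3/10}\le C_M$, and it bounds all higher norms uniformly in time. By (2.4),
$$\|\mathcal G\|\lesssim\|w\|\,\|w\|_{61,1/4}\lesssim\|w\|^{3/2}\|w\|_{62,1/4}^{1/2},$$
and therefore
$$\|\mathcal G(\tau)\|\le C(M,C_1)\,\epsilon^{3/2}e^{-\mu\tau}. \tag{5.4}$$
Duhamel's formula and Proposition 5.1 now yield
$$\|(1-P)w(\tau)\|\le\big(C\epsilon+C(M,C_1)\epsilon^{3/2}\big)e^{-\mu\tau}.$$
Choosing $C_1$ large and then $\epsilon$ small proves (5.3). If $\tau_*(p)$ is finite, Lemma A.1 continues the solution beyond it.

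**Choice of $p$.** Put $y=e^{\mu\tau}Pw$. At any time $\tau\le\tau_*(p)$ at which $|y|=\epsilon$, Proposition 5.1 and (5.4) give
$$\tfrac12\tfrac d{d\tau}|y|^2\ge\eta\epsilon^2-C(M,C_1)\epsilon^{5/2}>0 .$$
Suppose that $\tau_*(p)<\infty$ for every $p$. This transversality makes $\tau_*$ continuous, and it gives $\tau_*(p)=0$ when $|p|=\epsilon$. Then $p\mapsto y(\tau_*(p))$ retracts the closed ball onto its boundary, contradicting Brouwer's theorem.

So $\tau_*(p)=\infty$ for some $p$, and (5.3) is the first estimate in (2.6). The second follows by interpolation with the uniform bounds on the higher norms. ∎

## 6. Finite time blowup of the 3D axisymmetric Euler equations

### 6.1. Dynamic rescaling formulation

Let $D$ be as in Theorem 2, and use cylindrical coordinates $(r,\vartheta,z)$. After a dilation, the outermost circle of $\overline D\cap\{z=0\}$ is $r=1$. By symmetry, near this circle $D$ is given by $r<\varrho(z)$, where $\varrho$ is smooth and even and $\varrho(0)=1$. We use the coordinates
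$$y_1=z,\qquad y_2=\tfrac12(\varrho(z)^2-r^2).$$
Then $\partial_r=-r\partial_{y_2}$ and $\partial_z=e\cdot\nabla_y$, where $e=(1,\varrho\varrho'(y_1))$ is divergence free.

Let $\Psi$ be the stream function, so that $v^r=-\partial_z\Psi/r$, $v^z=\partial_r\Psi/r$ and $\Psi|_{y_2=0}=0$. Put $\tilde\omega=\omega^\vartheta/r$ and $\Gamma=rv^\vartheta$. Particles move by $\dot y=\nabla^\perp\Psi$, and the axisymmetric Euler equations become
$$(\partial_t+\nabla^\perp\Psi\cdot\nabla)\tilde\omega=\mathsf G\cdot\nabla(\Gamma^2),\qquad (\partial_t+\nabla^\perp\Psi\cdot\nabla)\Gamma=0,\qquad -\nabla\cdot(\mathsf A\nabla\Psi)=\tilde\omega .$$
Here
$$\mathsf G=r^{-4}e,\qquad \mathsf A=r^{-2}e\otimes e+e_2\otimes e_2,\qquad \mathsf G(0)=e_1,\qquad \mathsf A(0)=\mathrm{Id}.$$
We take $\tilde\omega$, $\Gamma$ and $v^z$ odd in $z$. The equations preserve these symmetries.

With $s=1-t/T=e^{c^*_\omega\tau}$ and $\ell=\ell_0s^\gamma$, define $\zeta=(\omega,\theta)$ by
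$$\tilde\omega(y,t)=s^{-1}\omega(y/\ell,\tau),\qquad \Gamma^2(y,t)=\ell s^{-2}\theta(y/\ell,\tau). \tag{6.1}$$

**Theorem 5.** *Given $M$, let $\epsilon$ be sufficiently small. Let $\omega_0,\Gamma_0\in C_c^\infty(\mathbb H)$ be odd in $x_1$, and suppose that $\zeta_0=(\omega_0,\Gamma_0^2)$ satisfies (2.5). For every sufficiently small $\ell_0$, there are $\xi\in\mathcal U$ with $\|\xi\|\le C\epsilon$ and an axisymmetric solution $v\in C^\infty(\overline D\times[0,T))$ of the Euler equations, tangent to $\partial D$, such that $\zeta(0)=\zeta_0+\xi$ and (2.6) holds. On the circle $r=1$, $z=0$,*
$$|\nabla\times v|\sim\big(h_*(0)/\ell_0\big)^{1/2}(1-t/T)^{-1-\gamma/2}\qquad\text{as }t\to T. \tag{6.2}$$

By item 3 of Theorem 3, the choice $\omega_0=\chi(x/R)^2\Omega$, $\Gamma_0=\chi(x/R)\,x_1\sqrt{h_*}$ is allowed for large $R$. So Theorem 5 implies Theorem 2. The exponent $1+\gamma/2\approx2.46$ is close to the vorticity growth exponent reported in [LH].

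### 6.2. The elliptic estimates

Fix a small $\delta>0$ so that the coordinates $y$ cover $|y|\le4\delta$. Cut off $\mathsf A-\mathrm{Id}$ and $\mathsf G-e_1$ radially between $|y|=3\delta$ and $|y|=4\delta$. For $\ell\le\delta$, put $\mathsf a(x)=\mathsf A(\ell x)$ and $g(x)=\mathsf G(\ell x)$. Then $|g|\le2$, and
$$|\mathsf a-\mathrm{Id}|+\langle x\rangle|\nabla\mathsf a|\le C\delta,\qquad \langle x\rangle^j|\nabla^j(\mathsf a-\mathrm{Id},\,g-e_1)|\le C_{j,\delta}\min(1,\ell\langle x\rangle), \tag{6.3}$$
where $C$ is independent of $\delta$.

Let $\omega$ be smooth, odd in $x_1$, and supported in $|x|\le\delta/\ell$. Let $v_{\rm mer}$ be the divergence-free meridional field, tangent to $\partial D$, with $\omega^\vartheta/r=\omega(y/\ell)$. It is unique because $D$ is simply connected or, in the cylinder, because $v^z$ is odd. The div–curl estimate gives $\|v_{\rm mer}\|_{L^2}\lesssim\|\omega(\cdot/\ell)\|_{L^2}$.

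Let $\Psi$ be the stream function of $v_{\rm mer}$. Let $\chi_\delta$ be a radial cutoff equal to $1$ on $|y|\le2\delta$ and supported in $|y|\le3\delta$. Define
$$B_\ell\omega(x)=\ell^{-2}(\chi_\delta\Psi)(\ell x).$$
As long as $\zeta$ is supported in $|x|\le\delta/\ell$, it solves (3.2) on all of $\mathbb H$ with $\psi=B_\ell\omega$.

**Lemma 6.1.** *If $\delta$ is small, then $\psi=B_\ell\omega$ satisfies (C3) with $L=-\nabla\cdot(\mathsf a\nabla)$, uniformly in $\ell\le\delta$ and for each of our three values of $\sigma$. For $\sigma\in\{\frac15,\frac14\}$,*
$$\|(B_\ell-B_0)\omega\|_{H^{k+2}_{\sigma-2}}\lesssim_k\ell^{1/20}\|\omega\|_{H^k_{\sigma+1/20}}. \tag{6.4}$$

*Proof.* We have $L\psi=\omega+\mathsf r(\ell x)$, where $\mathsf r$ is the commutator with $\chi_\delta$ applied to $\Psi$. It is supported in $2\delta\le|y|\le3\delta$, and $\Psi$ solves the homogeneous equation near this set. For $\sigma\le\sigma'<1$, local elliptic regularity gives
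$$\|\mathsf r\|_{H^k}\lesssim\|v_{\rm mer}\|_{L^2}\lesssim\ell\|\omega\|_{L^2}\lesssim\ell^{\sigma'}\|\omega\|_{H^0_{\sigma'}}.$$
Rescaling, we obtain
$$\|\mathsf r(\ell\,\cdot)\|_{H^k_\sigma}\lesssim_k\ell^{\sigma'-\sigma}\|\omega\|_{H^0_{\sigma'}}. \tag{6.5}$$
Since $\psi$ is odd, compactly supported, and zero on the wall,
$$\psi-B_0\omega=B_0\big[\mathsf r(\ell\,\cdot)+\nabla\cdot((\mathsf a-\mathrm{Id})\nabla\psi)\big]. \tag{6.6}$$
Apply Lemma 3.1 with $k=0$. By (6.3), the last term contributes at most $C\delta\|\psi\|_{H^2_{\sigma-2}}$, which is absorbed when $\delta$ is small. With (6.5) for $\sigma'=\sigma$, this gives $\|\psi\|_{H^2_{\sigma-2}}\lesssim\|\omega\|_{H^0_\sigma}$. Then (3.1) and (6.5) give (C3).

Now take $\sigma'=\sigma+\frac1{20}$. By (6.3), the last term in the bracket in (6.6) has $H^k_\sigma$ norm at most $C\ell^{1/20}\|\psi\|_{H^{k+2}_{\sigma'-2}}$. Estimate (6.4) follows from this bound, (6.5), (C3) and Lemma 3.1. ∎

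### 6.3. Proof of Theorem 5

We follow §5.2 with the same $P$, $\mathcal U$ and $\xi(p)$. Four points need to be checked.

**Smooth data.** The second component of $\xi(p)$ has the form $x_1^2h$, where $h$ is smooth, of size $O(\epsilon)$, and supported in a fixed ball. On a larger ball, $\Gamma_0^2/x_1^2\ge h_*/2$ by (2.5). Hence
$$\Gamma_0\big(1+x_1^2h/\Gamma_0^2\big)^{1/2}$$
is a smooth, odd, compactly supported square root of $\Gamma_0^2+x_1^2h$. For small $\ell_0$, (6.1) therefore defines smooth data in $\overline D$ that depend continuously on $p$.

By [EM], the Euler equations in $D$ have a unique local smooth solution. It depends continuously on the data and continues as long as its Sobolev norms remain bounded.

**Controlled family.** Add to the bootstrap assumption the condition that $\zeta$ is supported in $|x|\le\delta/\ell$. By Lemma 3.1 and (6.4) with $\sigma=\frac15$,
$$\|\nabla(u-u(\Omega))\|_{L^\infty}\lesssim\|w\|+\ell_0^{1/20}.$$
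Both velocities vanish at the origin, so (C1) follows from item 2 of Theorem 3. Conditions (C2) and (C3) follow from (2.4) and Lemma 6.1. Proposition 3.3 gives $\|\zeta\|_{62,3/10}\le C_M$ and uniform bounds on all higher norms.

On bounded intervals of $\tau$, the meridional velocity is thus bounded in every $H^m(D)$. So is $\Gamma$, which it transports. The Euler solution therefore continues.

**The support.** Lemma 6.1 gives $|u|\lesssim\langle x\rangle^{3/4}$. Along a trajectory of $V$, the quantity $m=\ell\langle x\rangle$ therefore satisfies $m'\le C\ell^{1/4}m^{3/4}$. Integrating,
$$m(\tau)^{1/4}\le m(0)^{1/4}+C\ell_0^{1/4}.$$
For small $\ell_0$, the support stays in $|x|\le\delta/(2\ell)$. This improves the added assumption.

**The forcing.** Equation (5.1) holds with the additional terms
$$-\nabla^\perp\big((B_\ell-B_0)\omega\big)\cdot\nabla\zeta+\big((g-e_1)\cdot\nabla\theta,\ 0\big)$$
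in $\mathcal G$. By (6.3), (6.4) and (2.4), their norm in $X$ is at most $C_M\ell_0^{1/20}e^{-c_l\tau/20}$. Since $c_l/20>\mu$, the bound (5.4) remains valid once $\ell_0\le\epsilon^{30}$.

The rest of §5.2 applies without change and proves (2.6).

Finally, on the circle $r=1$, $z=0$, only the radial component $-\partial_z\Gamma$ of the vorticity can be nonzero. There,
$$(\partial_z\Gamma)^2=\tfrac12\partial_{y_1}^2(\Gamma^2)=\tfrac12\ell^{-1}s^{-2}\partial_1^2\theta(0,\tau).$$
Since $\frac12\partial_1^2\theta(0,\tau)\to h_*(0)$, this proves (6.2). ∎

## Appendix A. Local well-posedness

**Lemma A.1.** *Let $\sigma\in\{\frac14,\frac3{10}\}$, and let $c_\omega$ be constant or given by (2.3). For data in $X^\infty_\sigma$, system (2.1) has a unique local solution in $C^1_\tau X^\infty_\sigma$. It continues as long as $\|\zeta\|_{4,\sigma}$ is bounded. For $k\ge3$, two solutions that are bounded in $X^{k+1}_\sigma$ satisfy*
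$$\|\zeta(\tau)-\zeta'(\tau)\|_{k,\sigma}\le e^{C\tau}\|\zeta(0)-\zeta'(0)\|_{k,\sigma}.$$

*Proof.* Consider $\partial_\tau f+(c_lx+u)\cdot\nabla f=h$, where $u$ is divergence free, tangent to the wall, and zero at the origin. For $m\ge3$, the product rule in (2.4) gives
$$\tfrac d{d\tau}\|f\|_{H^m_p}\le C\big(1+\|\nabla u\|_{H^{m-1}_0}\big)\|f\|_{H^m_p}+\|h\|_{H^m_p}. \tag{A.1}$$
Define $\zeta^{(j+1)}$ by solving (2.1) along characteristics, with $u$ and $c_\omega$ computed from $\zeta^{(j)}$. This preserves (Sym). By (A.1) and Lemma 3.1, the iterates are bounded in $X^4_\sigma$ and contract in $X^3_\sigma$, on a time interval depending only on $\|\zeta(0)\|_{4,\sigma}$.

For $k\ge5$, each commutator is a product of $i$ derivatives of $\nabla u$ and $k-i$ derivatives of $\omega$ or $\nabla\theta$. One factor carries at most $k-3$ derivatives, and we estimate it pointwise by (2.4). Thus
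$$\tfrac d{d\tau}\|\zeta^{(j+1)}\|_{k,\sigma}\lesssim\big(1+\|\zeta^{(j)}\|_{k-1,\sigma}+\|\zeta^{(j+1)}\|_{k-1,\sigma}\big)\big(\|\zeta^{(j)}\|_{k,\sigma}+\|\zeta^{(j+1)}\|_{k,\sigma}\big).$$
By induction on $k$, all norms are bounded on the same time interval. Interpolation then gives convergence in $X^\infty_\sigma$. Applying (A.1) to the difference of two solutions gives the stated estimate and uniqueness. ∎

## References

[ABC] L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Finite-time singularity formation for the three-dimensional Euler equations*, arXiv:2611.26772.

[C] J. Chen, *Asymptotically self-similar blowup for 3D incompressible Euler with $C^{1,1/3-}$ velocity II: 3D profiles, blowup, and limiting behavior*, arXiv:2605.15130.

[CH] J. Chen, T. Y. Hou, *Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis*, arXiv:2210.07191. Section numbers refer to the revised version whose §2.3.2 is "Exact vs. approximate profiles".

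[CH2] J. Chen, T. Y. Hou, *Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data II: Rigorous numerics*, arXiv:2305.05660.

[CHH] J. Chen, T. Y. Hou, D. Huang, *Asymptotically self-similar blowup of the Hou–Luo model for the 3D Euler equations*, Ann. PDE 8 (2022).

[CMZ] D. Córdoba, L. Martínez-Zoroa, F. Zheng, *Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\mathbb R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$*, Ann. PDE 11 (2025).

[Da] C. M. Dafermos, *Asymptotic stability in viscoelasticity*, Arch. Rational Mech. Anal. 37 (1970).

[E] T. M. Elgindi, *Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\mathbb R^3$*, Ann. of Math. 194 (2021).

[EM] D. G. Ebin, J. Marsden, *Groups of diffeomorphisms and the motion of an incompressible fluid*, Ann. of Math. 92 (1970).

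[EMR] M. Escobedo, S. Mischler, M. Rodriguez Ricard, *On self-similarity and stationary problem for fragmentation and coagulation models*, Ann. Inst. H. Poincaré Anal. Non Linéaire 22 (2005).

[GPV] I. M. Gamba, V. Panferov, C. Villani, *On the Boltzmann equation for diffusively excited granular media*, Comm. Math. Phys. 246 (2004).

[HL] D. Huang, X. Li, *Asymptotically self-similar finite-time blowups of the generalized Constantin–Lax–Majda model and the 1D Hou–Luo model*, arXiv:2611.37084.

[HQWW] D. Huang, X. Qin, X. Wang, D. Wei, *Exact self-similar finite-time blowup of the Hou–Luo model with smooth profiles*, Comm. Math. Phys. (2025).

[LH] G. Luo, T. Y. Hou, *Toward the finite-time blowup of the 3D axisymmetric Euler equations: a numerical investigation*, Multiscale Model. Simul. 12 (2014).

[MRRS] F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On the implosion of a compressible fluid II: Singularity formation*, Ann. of Math. 196 (2022).

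[O] OpenAI, *Finite time blowup for the Euler equation*, preprint (2026). See also the exposition by F. Zheng, arXiv:2610.02509.

[SWZ] F. Shao, D. Wei, Z. Zhang, *Finite-time blow-up for axisymmetric Euler equations with swirl*, arXiv:2612.10322.

[SWZZ] F. Shao, D. Wei, P. Zhang, Z. Zhang, *Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity*, arXiv:2605.19716.
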